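\documentclass[11pt,journal,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Example}{Example}
\newtheorem{Remark}{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\id}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pf}[1]{\noindent{\bf #1:}}
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}
\title{Decoding Reed--Muller codes \\ up to the Holevo limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a channel with a binary input and a quantum output, we ask whether Reed--Muller codes can be decoded with vanishing block error probability at every rate below the Holevo information of the uniform input. This is known for classical symmetric channels. For quantum outputs, earlier work recovers only a vanishing fraction of the codeword. We first analyze a recursion for estimating one bit and show that the inequality which accelerates it on classical channels is false for pure states. We then show that adding a little noise at the receiver, an idea taken from universal denoising, overcomes this and leads to a positive answer for {\em every} such channel with a finite dimensional output. For symmetric channels the error probability is exponentially small in the minimum distance, which is the best possible order. It follows that Reed--Muller codes achieve the secrecy capacity of degraded symmetric wiretap channels with strong secrecy, and that quantum Reed--Muller codes achieve the symmetric coherent information of every qubit channel.
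\end{abstract}

\section{Problem statement}
A binary-input classical-quantum channel $W$ maps $a\in\F$ to a density matrix $\rho_a$ on $\mathbb{C}^D$, and a word $x$ to $\rho_x=\bigotimes_j\rho_{x_j}$. With $S$ the von Neumann entropy and logarithms to base 2, let
\[
\chi(W)=S\Big(\frac{\rho_0+\rho_1}{2}\Big)-\frac{S(\rho_0)+S(\rho_1)}{2}.
\]
The channel is {\em symmetric} if $\rho_1=U\rho_0U$ for a unitary $U$ with $U^2=\id$. In that case $\chi(W)$ is its capacity~\cite{Hol98,SW97}. A {\em decoder} for a code $C$ is a family of operators $\Lambda_x\ge0$, $x\in C$, that sum to $\id$. Its error probability on $x$ is $P_e(x)=1-\tr\rho_x\Lambda_x$.

The Reed--Muller code $\RM(r,m)$ consists of the evaluations on $\F^m$ of all polynomials of degree at most $r$. It has length $n=2^m$, minimum distance $d=2^{m-r}$ and rate $R(r,m)=\Pr(\mathrm{Bin}(m,1/2)\le r)$. Its dual is $\RM(m-r-1,m)$. We consider sequences $r=r_m$ with
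\begin{equation}
R(r,m)\to R,\qquad 0<R<\chi(W),
\label{eq:rate}
\end{equation}
so that $r=m/2+O(\sqrt m)$ and $d=n^{1/2+o(1)}$. We ask if there always exist decoders with
\begin{equation}
\lim_{m\to\infty}\frac{1}{|\RM(r,m)|}\sum_{x\in\RM(r,m)}P_e(x)=0.
\label{eq:goal}
\end{equation}

For classical channels the question has been settled on the erasure channel~\cite{Kud17} and then on all symmetric channels, first for the bit error probability~\cite{RP24} and then for the block error probability~\cite{AS23}. Polar codes, which are tailored to the channel, reach $\chi(W)$ with quantum outputs~\cite{WG13}. For Reed--Muller codes with quantum outputs, the strongest result we know of is due to Mandal and Pfister~\cite{MP25}. They show that on a symmetric channel any prescribed $2^{o(\sqrt m)}$ of the $2^m$ bits can be decoded, which leaves~(\ref{eq:goal}) open.

We prove~(\ref{eq:goal}) for every $W$, and we obtain $\max_xP_e(x)\le2^{-\Omega(d)}$ when $W$ is symmetric (Theorem~\ref{thm:main}). The asymmetric case needs no random coset or scrambling, and we have not seen that statement even for classical channels. The decoder is not claimed to be efficient.

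The idea comes from Ordentlich's work on combining denoisers~\cite{Ord20}. An arbitrary rule can be so sensitive to single output symbols that statistics formed from it fail to concentrate. The remedy in~\cite{Ord20} is to run the rule on a slightly noisier observation and average over the added noise. This costs almost nothing, and the smoothed candidates can then be compared reliably. We apply this remedy to quantum measurements. The added noise will have a small constant rate, paid for by the gap in~(\ref{eq:rate}).

\section{Implications for secrecy and quantum error correction}
Let $\cE:a\mapsto\sigma_a$ be a second channel, and let $\bar\sigma=(\sigma_0+\sigma_1)/2$. Let $C_2\subset C_1$ be Reed--Muller codes whose rates tend to $R_2$ and $R_1$, where
\begin{equation}
\chi(\cE)<R_2<R_1<\chi(W).
\label{eq:nested}
\end{equation}
In coset coding, the message is a coset $u\in C_1/C_2$ and a uniformly random element of $u$ is sent. An eavesdropper with channel $\cE$ receives the average $\sigma_u$ of $\sigma_x$ over $x\in u$.

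\begin{Corollary}
\label{cor:wiretap}
If $W$ and $\cE$ are symmetric, then for every message $u$ both the error probability over $W$ and $\|\sigma_u-\bar\sigma^{\otimes n}\|_1$ are at most $2^{-n^{1/2-o(1)}}$.
\end{Corollary}

The message rate can thus approach $\chi(W)-\chi(\cE)$, which is the secrecy capacity when $\cE$ is a degraded version of $W$. Even for two binary symmetric channels, the strong secrecy results for Reed--Muller codes that we know of~\cite{PB23} stop short of this rate.

Next, take a quantum channel from one qubit to a finite dimensional system. Its isometric extension maps $\ket a$ to a joint state $\ket{\phi_a}$ of receiver and environment. Let $W$ and $\cE$ be given by the two marginals. Then $\chi(W)-\chi(\cE)$ is the coherent information at the maximally mixed input.

\begin{Corollary}
\label{cor:css}
Under~(\ref{eq:nested}), the CSS code of $C_2\subset C_1$, with a suitable choice of signs for its stabilizers, transmits entanglement at rate $R_1-R_2$ with fidelity at least $1-2^{-n^{1/2-o(1)}}$.
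\end{Corollary}

Both corollaries follow from Theorem~\ref{thm:main} by known reductions~\cite{Ren18,Dev05}, which we give in Section~\ref{sec:cor}.

\section{Bit estimator based approach}
Let $X$ be uniform on $\RM(r,m)$. Let $Y_j$ be the output at $j\in\F^m$, let $Y$ be all the outputs, and let $Y_{\sim j}$ be all but $Y_j$. A {\em random operator} is a family $F=(F_x)$ of operators on $Y$ indexed by codewords. We use the inner product
\[
\ip FG=E\,\tr(\rho_XF_X^\dagger G_X),\qquad\|F\|^2=\ip FF,
\]
and identify families whose difference has norm zero. We say that $F$ {\em lives on} $T\subseteq\F^m$ if $F_x$ depends only on $x|_T$ and acts as the identity outside $T$. It has {\em degree at most $k$} if it is a sum of terms that each live on at most $k$ positions.

Let $s_x=(-1)^{x_0}\id$. As in~\cite{MP25}, consider the mean squared error
\[
e(r,m)=\min_A\|s-A\|^2,
\]
where $A$ is a Hermitian operator on $Y_{\sim0}$ that does not depend on $x$. Clipping the spectrum of $A$ to $[-1,1]$ does not increase the error. By convexity, neither does averaging $A$ over the permutations of positions in $GL(m,2)$. We fix a minimizer that is invariant under these permutations and has $-\id\le A\le\id$.

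We will use the following standard fact. Given $N$ equiprobable states $\tau_u$ with average $\bar\tau$, the square root measurement $\Lambda_u=N^{-1}\bar\tau^{-1/2}\tau_u\bar\tau^{-1/2}$ satisfies
\begin{equation}
\tr\tau_u\Lambda_u\ge2^{-\ell_u},\qquad\ell_u=\log N-S(\tau_u\|\bar\tau).
\label{eq:pgm}
\end{equation}
Indeed, $\log(N\tr\tau_u\Lambda_u)$ is the sandwiched R\'enyi divergence of order 2, which is at least the relative entropy $S(\tau_u\|\bar\tau)$~\cite{ML13}. The $\ell_u$ are nonnegative, and their mean is the conditional entropy of $u$ given the state.

\begin{Lemma}
\label{lem:base}
If $\gamma=\chi(W)-R(r,m)>0$, then $e(r,m)\le1-(2^\gamma-1)^2$. If $e(r,m)\le1/2$, then $S(X|Y)\le n\,h(e(r,m))$, where $h$ is the binary entropy function.
\end{Lemma}

\pf{Proof}
Strong subadditivity gives $S(Y)\ge\sum_jS(Y_j|Y_{\sim j})$. The code is invariant under translations of $\F^m$, so
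\[
R(r,m)\ge\frac1nI(X;Y)\ge\chi(W)-I(Y_0;Y_{\sim0})\ge\chi(W)-I(X_0;Y_{\sim0}).
\]
Hence $S(X_0|Y_{\sim0})\le1-\gamma$. By~(\ref{eq:pgm}) and Jensen's inequality, a measurement $(\Lambda_0,\Lambda_1)$ on $Y_{\sim0}$ guesses $X_0$ with probability $(1+t)/2\ge2^{\gamma-1}$. The operator $t(\Lambda_0-\Lambda_1)$ has mean squared error at most $1-t^2$, which proves the first claim.

Measuring $A$ and taking the sign of the outcome guesses $X_0$ with error probability at most $e(r,m)$. The second claim follows from Fano's inequality and $S(X|Y)\le\sum_jS(X_j|Y)$.
\done

\noindent{\bf Decomposition by subspaces.}
For a linear subspace $V\subseteq\F^m$, let $E_V$ be the orthogonal projection onto the random operators that live on $V$. It takes the partial expectation in $\rho_x$ over the outputs outside $V$, followed by the conditional expectation given $X|_V$.

Any two subspaces $V,V'$ are coordinate subspaces in some basis, and in that basis the coefficients of the polynomial $X$ are independent. So $X|_V$ and $X|_{V'}$ are conditionally independent given $X|_{V\cap V'}$. It follows that $E_VE_{V'}F$ lives on $V\cap V'$, and therefore
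\begin{equation}
E_VE_{V'}=E_{V\cap V'}.
\label{eq:commute}
\end{equation}
On a joint eigenspace of these commuting projections, the subspaces with eigenvalue 1 are exactly those containing a certain smallest one. Thus every $F$ is an orthogonal sum $\sum_VF_V$, where $F_V$ lives on $V$ and $E_{V'}F=\sum_{V\subseteq V'}F_V$.

Take $F=s-A$ and write $e=e(r,m)$. Optimality of $A$ gives $\ip\id F=\ip AF=0$, so $\ip sF=\|F\|^2=e$. Since $F$ does not act on $Y_0$, the component $F_{\{0\}}$ is a scalar function of $x_0$. These identities force $F_{\{0\}}=es$. The remainder $\tilde F=F-es$ has squared norm $e(1-e)$. For $0<e<1$ define
\begin{equation}
\theta=\frac{1}{e(1-e)}\sum_{V\ne\{0\}}2^{-\dim V}\|F_V\|^2\le\frac12.
\label{eq:theta}
\end{equation}
The next lemma adapts the nesting and averaging arguments of~\cite{AS23b,PR25,MP25}.

\begin{Lemma}
\label{lem:rec}
If $r\le m$, $0<e<1$ and $e'=e(r,m+1)$, then
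\[
\frac{e'}{1-e'}\le(\theta+2^{-m})\frac{e}{1-e}.
\]
\end{Lemma}

\pf{Proof}
A subspace of dimension $t$ lies in at most a fraction $2^{-t}$ of the linear hyperplanes of $\F^m$. By invariance, $\|E_V\tilde F\|$ is the same for all such hyperplanes $V$. Averaging over them gives $\|E_V\tilde F\|^2\le\theta e(1-e)$.

Now work with $\RM(r,m+1)$. The restriction of $X$ to a linear hyperplane $H$ is uniform on a copy of $\RM(r,m)$. It therefore provides an estimator $A^H=(1-e)s-\tilde F^H$, with $\tilde F^H$ orthogonal to $s$. For $H\ne H'$, (\ref{eq:commute}) gives
\[
|\ip{\tilde F^H}{\tilde F^{H'}}|=|\ip{E_{H\cap H'}\tilde F^H}{E_{H\cap H'}\tilde F^{H'}}|\le\theta e(1-e).
\]
There are at least $2^m$ hyperplanes. So the average of the $A^H$ is $(1-e)s$ plus an orthogonal term of squared norm $v\le(\theta+2^{-m})e(1-e)$. Its best scalar multiple has error $v/(v+(1-e)^2)$, which proves the claim.
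\done

\section{Successful cases}
\begin{Example}{\em Any channel, one bit.}
\label{ex:any}
We have
\begin{equation}
0\le R(r,m)-R(r,m+1)=\tfrac12\Pr(\mathrm{Bin}(m,1/2)=r)\le\frac1{2\sqrt m}.
\label{eq:step}
\end{equation}
Under~(\ref{eq:rate}), set $\gamma=(\chi(W)-R)/3$ and $J=\lfloor\gamma\sqrt m/2\rfloor$. For large $m$, (\ref{eq:step}) gives $R(r,m-2J)\le\chi(W)-\gamma$. By Lemma~\ref{lem:base}, $e(r,m-2J)$ is bounded away from 1. Applying Lemma~\ref{lem:rec} $J$ times with $\theta\le1/2$ gives
\begin{equation}
e(r,m')\le2^{-\Omega(\sqrt m)}\qquad\text{for }m-J\le m'\le m.
\label{eq:weak}
\end{equation}
Here we also used that $e(r,\cdot)$ is nonincreasing. This is the rate of decay behind the result of~\cite{MP25}.
\end{Example}

To do better we must show that $\theta$ is small. Say that $W$ satisfies the {\em level inequality} with constant $K$ if, whenever $4k<2^{r+1}$,
\begin{equation}
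|\ip GM|^2\le K^k\,\ip\id G\,\|G\|\,\|M\|^2
\label{eq:level}
\end{equation}
for all random operators $G\ge0$ and all $M$ of degree at most $k$.

\begin{Example}{\em Classical channels.}
If all operators are diagonal, then $G$ and $M$ are ordinary random variables, and
\[
|E\,GM|^2\le E\,G\cdot E\,G|M|^2\le E\,G\cdot(E\,G^2)^{1/2}(E|M|^4)^{1/2}.
\]
In this case~(\ref{eq:level}) follows from hypercontractivity. Hypercontractivity is used in a similar way in~\cite{PR25}.
\end{Example}

\begin{Proposition}
\label{prop:entropy}
If $W$ satisfies the level inequality and~(\ref{eq:rate}) holds, then
\[
S(X|Y)\le n\,2^{-\Omega(\sqrt m\log m)}.
\]
\end{Proposition}

\pf{Proof}
Let $k$ be the power of two in $(m^{1/4}/2,m^{1/4}]$, and consider $\RM(r,m')$ with $m-J\le m'<m$. We may assume that $e=e(r,m')>0$. Let $F'$ be the sum of the $F_V$ with $|V|\le k$.

The random operator $G=sF=\id-sA$ is positive semidefinite, and $\ip\id G=\|G\|^2=e$. Every subspace contains position $0$, so $M=sF'$ has degree at most $k$. Since $\ip GM=\|F'\|^2=\|M\|^2$, inequality~(\ref{eq:level}) gives $\|F'\|^2\le K^ke^{3/2}$. Hence
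\[
\theta\le\frac{K^k\sqrt e}{1-e}+\frac1{2k}.
\]
By~(\ref{eq:weak}) the first term is $2^{-\Omega(\sqrt m)}$. So for large $m$, each of the last $J$ applications of Lemma~\ref{lem:rec} gains a factor of at most $2m^{-1/4}$. Thus $e(r,m)\le2^{-\Omega(\sqrt m\log m)}$, and Lemma~\ref{lem:base} completes the proof.
\done

The factor $\log m$ matters because it reaches a range of weights in which the code has few words. The following is a form of the bound of Kaufman, Lovett and Porat~\cite{KLP12}, proved by their method.

\begin{Lemma}
\label{lem:weights}
Fix $c>0$ and assume~(\ref{eq:rate}). Uniformly in $d\le w\le n2^{-c\sqrt m\log m}$, the number of codewords of weight at most $w$ is $2^{o(w)}$.
\end{Lemma}

\pf{Proof}
Choose $j$ with $n/(8w)<2^j\le n/(4w)$, and let $x$ be a codeword of weight at most $w$. For a subspace $V$ of dimension $j$, put $x^V(u)=\sum_{v\in V}x(u+v)$. This is a polynomial of degree at most $r-j$ on $\F^m/V$. For a uniformly random $V$ and any $u$,
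\[
\Pr(x^V(u)\ne x(u))\le w\,\frac{2^j-1}{n-1}\le\frac14.
\]
By Hoeffding's inequality, the majority of $8m+1$ independent copies of $x^V$ is wrong at $u$ with probability less than $1/n$. So $x$ equals some such majority. Counting the subspaces and the polynomials, the logarithm of the number of $x$ is at most
\[
(8m+1)\big(m^2+8w\,R(r-j,m-j)\big).
\]
We have $j\ge c\sqrt m\log m-3$ and $r=m/2+O(\sqrt m)$. For large $m$, Hoeffding's inequality then gives $R(r-j,m-j)\le\exp(-j^2/(8m))=m^{-\omega(1)}$. Since also $m^3=o(d)$, the bound is $o(w)$.
\done

\section{Problematic cases}
On a classical channel one can now finish as in~\cite{AS23}: form a list of likely codewords, and use a little additional information to choose among them. We describe the difficulties in carrying this out for a general $W$.

{\em Pure states.}
The level inequality can be false. Let $W$ be symmetric with $\rho_0=\ket0\bra0$ on a qubit. Let $M_0=n^{-1/2}\sum_j\mathsf X_j$, where $\mathsf X_j$ is the bit flip on $Y_j$, and let $G_0$ project onto the unit vector
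\[
\sqrt\epsilon\,\ket{0^n}+\sqrt{1-\epsilon}\,M_0\ket{0^n}.
\]
Define $G_x$ and $M_x$ by conjugating with $\bigotimes_jU^{x_j}$. Then $M$ has degree one, and
\[
\|M\|=1,\qquad\ip\id G=\|G\|^2=\epsilon,\qquad|\ip GM|^2=\epsilon(1-\epsilon).
\]
For small $\epsilon$ this violates~(\ref{eq:level}) with any $K$. A rare quantum event can thus be almost entirely of degree one, even when it is invariant under all permutations.

{\em Sensitive decoders.}
A quantum output has no posterior distribution from which to read off a list. By~(\ref{eq:pgm}), a bound on $S(X|Y)$ does provide a decoder with a small but useful success probability. One might treat $\Lambda_x$ as a score and list the words whose score exceeds a threshold.

For an arbitrary decoder this fails, as a parity example in the spirit of~\cite{Ord20} shows. Take a good decoder for a binary symmetric channel, and change it to output the zero word whenever the received word has odd weight. It still succeeds about half the time. But for $x\ne0$ the score of the transmitted word is exactly zero about half the time, so no positive threshold gives a reliable list.

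\section{Smoothed decoders}
Both examples are fragile, and a little noise removes them. For $0<q<1$ let
\[
\cD(A)=(1-q)A+q\,\tr(A)\frac{\id}{D}.
\]
This map replaces an output by the maximally mixed state with probability $q$. It is unital and equal to its own adjoint. Let $W'$ and $W''$ be the channels with outputs $\rho'_a=\cD(\rho_a)$ and $\rho''_a=\cD(\rho'_a)$. All eigenvalues of these states are at least $q/D$. The first difficulty is therefore resolved by the following key lemma, which is proved in Section~\ref{sec:level}.

\begin{Lemma}
\label{lem:level}
A channel whose two output states have all eigenvalues at least $\lambda>0$ satisfies the level inequality with $K=42D^2/\lambda^2$.
\end{Lemma}

For the second difficulty, given any decoder $(\Lambda_x)$, define its {\em smoothed version}
\[
\overline\Lambda_x=\cD^{\otimes n}(\Lambda_x).
\]
This is the decoder that adds noise and then applies $(\Lambda_x)$, averaged over the noise. Unlike the original scores, the smoothed scores can be thresholded.

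\begin{Lemma}
\label{lem:list}
Let $\nu=4D/q$ and $L>0$. Let $\Pi_x$ project onto the eigenvectors of $\overline\Lambda_x$ with eigenvalue at least $2^{-\nu L}$. Then $\sum_x\Pi_x\le2^{\nu L}\id$, and
\[
\tr\rho''_x\Lambda_x\ge2^{-L}\quad\text{implies}\quad\tr\rho'_x(\id-\Pi_x)\le2^{-L}.
\]
\end{Lemma}

The projectors $\Pi_x$ play the role of a list of size $2^{\nu L}$. They need not commute, so the list cannot be written down. It can still be searched, using the outputs that the added noise discards.

\begin{Lemma}
\label{lem:select}
If $\rho_0\ne\rho_1$, there is $\kappa\in(0,1)$, depending only on $W$ and $q$, with the following property. For any code and any projectors $\Pi_x$, some decoder for $W$ has
\begin{equation}
P_e(x)\le4\tr\rho'_x(\id-\Pi_x)+4\sum_{y\ne x}\kappa^{|x+y|}\tr\rho'_x\Pi_y
\label{eq:select}
\end{equation}
for all codewords $x$. Here $y$ ranges over the code and $|\cdot|$ is the Hamming weight.
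\end{Lemma}

Lemmas~\ref{lem:list} and~\ref{lem:select} are proved below. Together the three lemmas give our result.

\begin{Theorem}
\label{thm:main}
Let $W$ be any binary-input classical-quantum channel with a finite dimensional output, and assume~(\ref{eq:rate}). There is $c>0$ such that, for all large $m$, the code $\RM(r,m)$ has a decoder with
\[
P_e(x)\le2^{-cd}
\]
for all codewords $x$ outside an exceptional set of relative size at most $2^{-c\sqrt m\log m}$. In particular, (\ref{eq:goal}) holds. If $W$ is symmetric, the exceptional set is empty.
\end{Theorem}

\pf{Proof}
By continuity, fix $q$ with $\chi(W'')>R$. Lemma~\ref{lem:level} and Proposition~\ref{prop:entropy} give $c_1>0$ such that, over $W''$ and for large $m$,
\[
S(X|Y)\le n2^{-2c_1\sqrt m\log m}.
\]
Set $L=n2^{-c_1\sqrt m\log m}$. Let $(\Lambda_x)$ be the square root measurement for the states $\rho''_x$, with $\ell_x$ as in~(\ref{eq:pgm}). Call $x$ exceptional if $\ell_x>L$. By Markov's inequality, the fraction of such words is at most $2^{-c_1\sqrt m\log m}$.

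If $W$ is symmetric, conjugation by $\bigotimes_jU^{x_j}$ takes $\rho''_0$ to $\rho''_x$ and fixes the average output state of the code. Then $\ell_x=S(X|Y)$ for all $x$, and no word is exceptional.

Apply Lemma~\ref{lem:select} to the projectors of Lemma~\ref{lem:list}. If $x$ is not exceptional, then $\tr\rho'_x(\id-\Pi_x)\le2^{-L}$. Split the sum in~(\ref{eq:select}) at distance $w^*=(\nu+1)L/\log(1/\kappa)$. The words farther than $w^*$ contribute at most
\[
\kappa^{w^*}\tr\Big(\rho'_x\sum_y\Pi_y\Big)\le\kappa^{w^*}2^{\nu L}=2^{-L}.
\]
By Lemma~\ref{lem:weights} with $c=c_1/2$, the others contribute at most
\[
\sum_{d\le w\le w^*}2^{o(w)}\kappa^w\le2^{-\Omega(d)}.
\]
Since $L\ge d$ for large $m$, the theorem follows.
\done

\begin{Remark}
The order $d$ of the exponent cannot be improved unless $\rho_0$ and $\rho_1$ are orthogonal. Let $f=\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1$. Any set containing more than half the codewords includes two at distance $d$. Their output states have fidelity $f^d$, so one of the two has error probability at least $f^{2d}/4$.
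\end{Remark}

\begin{Remark}
Lemmas~\ref{lem:list} and~\ref{lem:select} apply to any code of minimum distance $d$, linear or not. Taking $L=cd$ with $c$ small, a success probability of $2^{-cd}$ over $W''$ for every codeword implies an error probability of $2^{-\Omega(d)}$ over $W$. This is a quantum counterpart of the sharp threshold theorem of Tillich and Z\'emor~\cite{TZ00}.
\end{Remark}

\pf{Proof of Lemma~\ref{lem:list}}
The first claim follows from $\Pi_x\le2^{\nu L}\overline\Lambda_x$ and $\sum_x\overline\Lambda_x=\id$.

For the second we use reverse hypercontractivity, which was applied to classical decoders in~\cite{LHV19}. Let $\tau=\bigotimes_j\tau_j$ be a product of positive definite states, and let $\Phi=\bigotimes_j\Phi_j$ with $\Phi_j(A)=(1-\delta)A+\delta\tr(\tau_jA)\id$. For $T>0$ and $p\ne0$, put
\[
\|T\|_{p,\tau}=\Big(\tr\big(\tau^{1/(2p)}T\tau^{1/(2p)}\big)^p\Big)^{1/p}.
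\]
Beigi, Datta and Rouz\'e~\cite{BDR20} prove that
\[
\|\Phi(T)\|_{p',\tau}\ge\|T\|_{p,\tau}\quad\text{whenever }p'\le p<1\text{ and }1-\delta\le\frac{1-p}{1-p'}.
\]
We may take $p=\delta/2$ and $p'=-p$. The Araki--Lieb--Thirring inequality gives $\tr(\tau^{1/(2p)}B\tau^{1/(2p)})^p\ge\tr\tau B^p$ for $B\ge0$ and $0<p\le1$. Apply it with $B=\Phi(T)^{-1}$ and with $B=T$. For $0<T\le\id$ we obtain
\begin{equation}
\tr\tau\,\Phi(T)^{-p}\le\|\Phi(T)\|_{-p,\tau}^{-p}\le\|T\|_{p,\tau}^{-p}\le\frac1{\tr\tau T^p}\le\frac1{\tr\tau T}.
\label{eq:reverse}
\end{equation}
By continuity, the inequality between the outer terms also holds for nonzero $T$ with $0\le T\le\id$.

Now fix $x$, and take $\tau_j=\rho'_{x_j}$, $\delta=q/D$ and $\alpha=(1-q)/(1-\delta)\le1$. The map
\[
\Xi_j(A)=\alpha A+\delta\tr\big((\id-\alpha\tau_j)A\big)\id
\]
is completely positive and unital, and substitution shows that $\cD=\Phi_j\circ\Xi_j$. Hence $\overline\Lambda_x=\Phi(T)$, where $T=(\bigotimes_j\Xi_j)(\Lambda_x)$ satisfies $0\le T\le\id$. Since $\Phi$ preserves expectations in $\tau$,
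\[
\tr\tau T=\tr\rho'_x\overline\Lambda_x=\tr\rho''_x\Lambda_x\ge2^{-L}.
\]
Finally, $p\nu=2$, so~(\ref{eq:reverse}) and Markov's inequality give
\[
\tr\rho'_x(\id-\Pi_x)\le2^{-2L}\tr\tau\,\overline\Lambda_x^{\,-p}\le2^{-L}.
\]
\done

\pf{Proof of Lemma~\ref{lem:select}}
Fix a measurement of one output whose outcome distributions under $\rho_0$ and $\rho_1$ differ. Let $\beta<1$ be their Bhattacharyya coefficient. The decoder works as follows.
\begin{enumerate}
\item Put each position in a set $Q$ independently with probability $q$. Measure the outputs in $Q$, and replace each of them by $\id/D$.
\item Order the codewords by decreasing likelihood of the measured outcomes, breaking ties by a fixed rule.
\item In this order, apply the measurements $\{\Pi_y,\id-\Pi_y\}$. Output the first $y$ that is accepted, or an arbitrary codeword if none is.
\end{enumerate}
Suppose $x$ is sent. Given $Q$, the state after the first step is a product state $\rho_x^Q$ that does not depend on the outcomes. Its average over $Q$ is $\rho'_x$.

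Gao's union bound~\cite{Gao15} states that projective measurements applied in sequence to $\rho$ yield the outcomes $P_1,\dots,P_N$ with probability at least $1-4\sum_i\tr\rho(\id-P_i)$. So, given $Q$ and the ordering, the error probability is at most
\[
4\tr\rho_x^Q(\id-\Pi_x)+4\sum_{y\text{ before }x}\tr\rho_x^Q\Pi_y.
\]
Given $Q$, the word $y$ precedes $x$ with probability at most $\beta^{|Q\cap\Delta|}$, where $\Delta$ is the support of $x+y$. Set $\kappa=1-q(1-\beta)/D$. Since $\rho'_a\le\id$, we have
\[
(1-q)\rho_a+q\beta\frac\id D=\rho'_a-(1-\kappa)\id\le\kappa\rho'_a.
\]
Inequalities between positive semidefinite operators are preserved under tensor products, so
\[
E_Q\big[\beta^{|Q\cap\Delta|}\rho_x^Q\big]
=\bigotimes_{j\in\Delta}\Big((1-q)\rho_{x_j}+q\beta\frac\id D\Big)\otimes\bigotimes_{j\notin\Delta}\rho'_{x_j}
\le\kappa^{|\Delta|}\rho'_x.
\]
Averaging over the outcomes and over $Q$ proves~(\ref{eq:select}).
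\done

\section{Proof of Lemma~\ref{lem:level}}
\label{sec:level}
Because the states are invertible, we can define
\[
M'_x=\rho_x^{-1/2}M_x\rho_x^{1/2}.
\]
This step is the one that is unavailable for pure states. Conjugating by a product operator does not raise the degree, and the proof rests on the resulting fourth moment bound.

\begin{Proposition}
\label{prop:fourth}
If $M$ has degree at most $k$ and $4k<2^{r+1}$, then
\[
\|M'M'^\dagger\|\le(42D^2/\lambda^2)^k\|M\|^2.
\]
\end{Proposition}

\pf{Proof}
The dual code has minimum distance $2^{r+1}$, so any $4k$ bits of $X$ are independent and uniform. As in~\cite{Bar15}, this lets us compute low degree moments as if all bits were independent.

Consider pairs $f=(f_0,f_1)$ of $D\times D$ matrices, with inner product $\frac12\sum_a\tr(\rho_af_a^\dagger g_a)$. Choose an orthonormal basis $f^0,\dots,f^{2D^2-1}$ with $f^0=(\id,\id)$. Each $f^i_a$ has operator norm at most $\sqrt{2/\lambda}$. Hence
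\[
g^i_a=\rho_a^{-1/2}f^i_a\rho_a^{1/2}
\]
has operator norm at most $b=\sqrt2/\lambda$. We have $g^0=f^0$, and for $i\ne0$
\begin{equation}
\frac12\sum_a\tr\rho_ag^i_a=\frac12\sum_a\tr\rho_af^i_a=0.
\label{eq:centered}
\end{equation}
The adjoints of these $g^i$ have mean zero as well. Expand
\[
M_x=\sum_\alpha c_\alpha\bigotimes_jf^{\alpha_j}_{x_j},\qquad
M'_x=\sum_\alpha c_\alpha\bigotimes_jg^{\alpha_j}_{x_j},
\]
where each index vector $\alpha$ has at most $k$ nonzero entries. Then $\|M\|^2=\sum_\alpha|c_\alpha|^2$. Let $u_T$ be the sum of $|c_\alpha|$ over the $\alpha$ with support $T$. By the Cauchy--Schwarz inequality,
\begin{equation}
\sum_Tu_T^2\le(2D^2)^k\|M\|^2.
\label{eq:usum}
\end{equation}

Now expand $\|M'M'^\dagger\|^2=E\tr(\rho_XM'_XM'^\dagger_XM'_XM'^\dagger_X)$ as a sum over four index vectors, with supports $T_1,\dots,T_4$. Each expectation factors over positions. By~(\ref{eq:centered}), it vanishes if some position belongs to exactly one of the $T_i$. Otherwise its modulus is at most $b^{4k}$. Thus
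\begin{equation}
\|M'M'^\dagger\|^2\le b^{4k}\sum\nolimits^{*}u_{T_1}u_{T_2}u_{T_3}u_{T_4},
\label{eq:star}
\end{equation}
where the starred sum is over quadruples that cover no position exactly once.

We compare this sum with a classical moment. Let $\xi_j$ be independent, equal to $2$ with probability $1/3$ and to $-1$ otherwise. Their first four moments are $0,2,2,6$. So the starred sum is at most $EP^4$, where $P=\sum_Tu_T\prod_{j\in T}\xi_j$.

For a function of degree at most $k$ on a finite product space whose one-coordinate probabilities are at least $1/3$, hypercontractivity gives $EP^4\le27^k(EP^2)^2$~\cite[Theorem 10.21]{OD14}. By~(\ref{eq:usum}),
\[
EP^2=\sum_T2^{|T|}u_T^2\le(4D^2)^k\|M\|^2.
\]
Substituting in~(\ref{eq:star}) gives $\|M'M'^\dagger\|^2\le(1728D^4/\lambda^4)^k\|M\|^4$, and $1728<42^2$.
\done

\pf{Proof of Lemma~\ref{lem:level}}
We suppress the subscript $X$. Since $M\rho M^\dagger=\rho^{1/2}M'M'^\dagger\rho^{1/2}$, two applications of the Cauchy--Schwarz inequality for the trace inner product give
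\begin{align*}
|\ip GM|^2
&=\big|E\tr\big[(G^{1/2}\rho^{1/2})^\dagger\,G^{1/2}M\rho^{1/2}\big]\big|^2\\
&\le E\tr(\rho G)\cdot E\tr(GM\rho M^\dagger)\\
&=\ip\id G\cdot E\tr\big[(G\rho^{1/2})(M'M'^\dagger\rho^{1/2})\big]\\
&\le\ip\id G\,\|G\|\,\|M'M'^\dagger\|.
\end{align*}
Proposition~\ref{prop:fourth} now gives~(\ref{eq:level}).
\done

\section{Proofs of Corollaries~\ref{cor:wiretap} and~\ref{cor:css}}
\label{sec:cor}
Write $f(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ for the fidelity. Below, $\eta$ denotes a quantity that is at most $2^{-n^{1/2-o(1)}}$. Both proofs use the duality between decoding and secrecy~\cite{Ren18}, in the following form.

\begin{Proposition}
\label{prop:dual}
Let $\cE$ be any binary-input channel with a finite dimensional output. Let $C$ be Reed--Muller codes whose rates tend to a limit in $(\chi(\cE),1)$. For $a$ uniform on $\F^n$,
\[
E_a\,f(\sigma_{a+C},\bar\sigma^{\otimes n})\ge1-\eta.
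\]
\end{Proposition}

\pf{Proof}
Let $\ket{\phi_0},\ket{\phi_1}$ purify $\sigma_0,\sigma_1$, and let $\ket\Gamma=2^{-1/2}(\ket0\ket{\phi_0}+\ket1\ket{\phi_1})$. Let $\mathsf Z$ be the phase flip on the first qubit. Define the dual channel as the map from $z\in\F$ to the state $\mathsf Z^z\ket\Gamma$ with the eavesdropper's system traced out.

This channel is symmetric. Each of its outputs has entropy $S(\bar\sigma)$, and their average has entropy $1+(S(\sigma_0)+S(\sigma_1))/2$. Its capacity is therefore $1-\chi(\cE)$. By Theorem~\ref{thm:main}, $C^\perp$ has a decoder $(\Lambda_z)$ for it with error probability at most $\eta$.

Write $\ket{\Gamma^n}$ for $n$ copies of $\ket\Gamma$, and $\mathsf Z^z=\bigotimes_j\mathsf Z^{z_j}$. The vectors
\[
|C^\perp|^{-1/2}\sum_{z\in C^\perp}(-1)^{z\cdot a}\mathsf Z^z\ket{\Gamma^n}
\quad\text{and}\quad
|C^\perp|^{-1/2}\sum_{z\in C^\perp}(-1)^{z\cdot a}\ket z\ket{\Gamma^n}
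\]
purify $\sigma_{a+C}$ and $\bar\sigma^{\otimes n}$, respectively. Apply to the first the isometry $\sum_z\ket z\otimes\mathsf Z^z\sqrt{\Lambda_z}$, which does not act on the eavesdropper's systems. Take the inner product with the second and average over $a$. The cross terms vanish, leaving
\[
\frac1{|C^\perp|}\sum_z\bra{\Gamma^n}\mathsf Z^z\sqrt{\Lambda_z}\,\mathsf Z^z\ket{\Gamma^n}\ge1-\eta,
\]
since $\sqrt{\Lambda_z}\ge\Lambda_z$. Uhlmann's theorem gives the claim.
\done

\pf{Proof of Corollary~\ref{cor:wiretap}}
Reliability is Theorem~\ref{thm:main} for $C_1$. For symmetric $\cE$, the fidelity in Proposition~\ref{prop:dual} with $C=C_2$ does not depend on $a$. The bound $\|\rho-\sigma\|_1\le2\sqrt{1-f(\rho,\sigma)^2}$ completes the proof.
\done

\pf{Proof of Corollary~\ref{cor:css}}
We follow~\cite{Dev05}. Choose $a,b\in\F^n$ uniformly and independently, and encode $u\in C_1/C_2$ as
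\[
|C_2|^{-1/2}\sum_{x\in u}(-1)^{b\cdot x}\ket{a+x}.
\]
The pair $(a,b)$ determines the signs of the stabilizers. Sending half of a maximally entangled state produces
\[
|C_1|^{-1/2}\sum_{x\in C_1}(-1)^{b\cdot x}\ket{x+C_2}\ket{\phi_{a+x}},
\]
where the first register is the reference.

The channel that adds a uniform bit to the input of $W$, and reveals this bit to the receiver, is symmetric with capacity $\chi(W)$. Theorem~\ref{thm:main} for this channel gives decoders $(\Lambda^a_x)$ for the cosets $a+C_1$, with error probability at most $\eta$ on average over $a$. The receiver applies the isometry $\sum_x(-1)^{b\cdot x}\ket x\otimes\sqrt{\Lambda^a_x}$. Consider the inner product of the result with
\[
\ket{\Theta_a}=|C_1|^{-1/2}\sum_{x\in C_1}\ket{x+C_2}\ket x\ket{\phi_{a+x}}.
\]
Averaging over $b$ removes the cross terms, so its mean is at least $1-\eta$.

In $\ket{\Theta_a}$ the receiver can compute $u=x+C_2$ coherently. Given $u$, the environment is in the state $\sigma_{a+u}$, and the receiver holds a purification of it. The receiver now applies, controlled on $u$, the Uhlmann isometry toward one fixed purification of $\bar\sigma^{\otimes n}$. The target is the product of that purification with a maximally entangled state. By Proposition~\ref{prop:dual}, the image of $\ket{\Theta_a}$ has mean inner product at least $1-\eta$ with the target.

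Each of the two approximations has mean squared norm error at most $2\eta$. So for some $(a,b)$ the final state is within squared distance $8\eta$ of the target, and the fidelity is at least $1-4\eta$.
\done

\end{document}
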